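\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cone}{\mathbf{C}}
\newcommand{\cyl}{\mathfrak{C}}
\newcommand{\HL}{\mathbf{C}_{\mathrm{HL}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title[Special Lagrangians asymptotic to cylinders]{A Bernstein theorem for special Lagrangians asymptotic to cylindrical cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper treats a Bernstein problem for special Lagrangian submanifolds whose blow-down is a singular cylinder. The model case comes from the family of Harvey and Lawson [HL],
\begin{equation}\label{Ela}
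L_{j,a}=\left\{z\in\C^{3}:\ |z_{j}|^{2}-a=|z_{l}|^{2}\ \text{for } l\neq j,\ \ z_{1}z_{2}z_{3}\in[0,\infty)\right\},
\end{equation}
where $j=1,2,3$ and $a\geq0$. For $a=0$ this is a cone $\HL$ over a torus, and for $a>0$ it is smooth and asymptotic to $\HL$. Ye [Y, Conjecture 1.8] conjectured that every special Lagrangian asymptotic to $\R^{k}\times\HL$ is a translate of some $\R^{k}\times L_{j,a}$. We prove this conjecture by way of a general splitting theorem.

By a \emph{special Lagrangian cycle} we mean a locally integral $n$-current without boundary in an open subset of $\C^{n}$, calibrated by $\operatorname{Re}dz_{1}\wedge\cdots\wedge dz_{n}$. It is \emph{entire} if the open set is $\C^{n}$. A \emph{tangent cone at infinity} of an entire cycle $N$ is the limit of $N/\rho_{i}$ along some sequence $\rho_{i}\to\infty$.

Throughout, $\cone\subset\C^{m}$, $m\geq3$, is a special Lagrangian cone of multiplicity one with smooth compact link $\Sigma$. Linear functions restrict to eigenfunctions of $-\triangle_{\Sigma}$ with eigenvalue $m-1$. Our only assumption on $\cone$ is
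\begin{equation}\label{Espec}
\Sigma\ \text{is connected, and its first nonzero eigenvalue is } m-1,\ \text{with multiplicity } 2m.
\end{equation}

\begin{theorem}\label{Tsplit}
Suppose $\cone$ satisfies \eqref{Espec}, and $N$ is an entire special Lagrangian cycle in $\C^{k+m}$ having $\R^{k}\times\cone$ as one of its tangent cones at infinity. Then $N$ is a translate of $\R^{k}\times N'$, where $N'$ is an entire special Lagrangian cycle in $\C^{m}$ and $N'/r\to\cone$ as $r\to\infty$.
\end{theorem}

Condition \eqref{Espec} holds for every cone with connected link that is stable in the sense of Joyce [J2]. It also holds for the Harvey--Lawson cone over $T^{m-1}$ in every dimension $m\geq3$, although these cones are unstable for $m\geq4$ (see Lemma \ref{Lcyl}). For $m=3$ we identify $N'$.

\begin{theorem}\label{THL}
Suppose an entire special Lagrangian cycle $N$ in $\C^{k+3}$ has $\R^{k}\times\HL$ as one of its tangent cones at infinity. Then $N$ is a translate of $\R^{k}\times L_{j,a}$ for some $j\in\{1,2,3\}$ and $a\geq0$.
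\end{theorem}

The classification has a local consequence. Write points of $\C^{k+3}$ as $(x+iy,z')$ with $x,y\in\R^{k}$, and set $Z=\{|x|\leq1,\ |(y,z')|\leq1\}$. By Allard's theorem, a special Lagrangian cycle close to $\R^{k}\times\HL$ contains a torus $T$ which is a small normal graph over $\{0\}\times\Sigma$. The Liouville form $\lambda$ is closed on $T$, and its periods decide whether the cycle is smooth.

\begin{theorem}\label{Tloc}
Let $k\geq1$ and $\eta>0$. The following holds for every special Lagrangian cycle $N$ in $B_{4}\subset\C^{k+3}$ that is sufficiently close to $\R^{k}\times\HL$ in the weak topology.

\emph{(a)} If $\lambda|_{T}$ is not exact, then $N$ is smooth in $Z$.

\emph{(b)} If $\lambda|_{T}$ is exact, then the singular set of $N$ in $Z$ is the graph of a $C^{1}$ map over $\{|x|\leq1\}$ with Lipschitz constant at most $\eta$. Every tangent cone at a point of this graph is a rotation of $\R^{k}\times\HL$.
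\end{theorem}

Theorem \ref{Tsplit} fails without a spectral hypothesis. Among Joyce's special Lagrangians swept out by paraboloids [J1, Section 7] are smooth examples in $\C^{1+m}$ that are not products. Their blow-down is $\R\times(P_{1}\cup P_{2})$ for two transverse planes $P_{1},P_{2}$, so the cross-section has a disconnected link.

The closest earlier work is that of Ye [Y]. He assumed that $\cone$ is stable with connected link and that $N$ is \emph{exact}, meaning that $\lambda$ has a primitive on the regular part of $N$. Under these assumptions he proved that an entire $N$ asymptotic to $\R^{k}\times\cone$ is a translate of it, and that a local $N$ close to $\R^{k}\times\cone$ is singular along a $C^{1,\alpha}$ graph. His proof builds on the work of Collins and Li [CL] on uniqueness of cylindrical tangent cones, and it uses the primitive of $\lambda$ throughout. The smoothings \eqref{Ela} are not exact, so they lie outside that theory.

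The case $k=0$ of Theorem \ref{THL} is due to Imagi [I]; we include a short independent proof. For minimal hypersurfaces, classification theorems were proved near quadratic cones by Simon and Solomon [SS] and by Edelen and Spolaor [ES], and on one side of a cylindrical cone by Simon [S3] and by Edelen and Sz\'ekelyhidi [ESz].

The idea behind Theorem \ref{Tsplit} is to count harmonic functions. The affine functions on $\C^{k+m}$ are harmonic on $N$, and they form a space of dimension $1+2k+2m$. By \eqref{Espec}, the cylinder carries only $1+k+2m$ independent harmonic functions of at most linear growth. So $k$ independent affine functions ought to vanish on $N$. Since $N$ is Lagrangian, their Hamiltonian vector fields are then tangent to $N$, and $N$ splits.

Counts of this kind go back to Cheeger, Colding and Minicozzi [CCM]. Colding and Minicozzi [CM] used one to bound the codimension of ancient mean curvature flows. Coordinate functions were used as harmonic functions near special Lagrangian cylinders in [CL].

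The count requires $N$ to be close to the cylinder at all large scales, while we know this only along a sequence. To bridge the gap we run the count on finite ranges of scales. It shows that a transverse slice of $N$ is minimal up to a summable error, and Simon's \L ojasiewicz argument [S2] then applies to the slice. For this reason no integrability of $\cone$ is needed.

Theorem \ref{THL} follows from a second count, with quadratic moment maps in place of affine functions. Theorem \ref{Tloc} is deduced from Theorem \ref{THL} by a compactness argument in the spirit of [ES].

\textbf{Notation.} We put $n=k+m$, $S=\R^{k}\times\{0\}$ and $\cyl=\R^{k}\times\cone$. The position vector is $X$, the complex structure is $J$, and a \emph{rotation} is an element of $SU(n)$. We use the same letter for a cycle, its support and its mass measure. The density ratio of $N$ in the closed ball of center $p$ and radius $r$ is $\Theta_{N}(p,r)$. We set
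\[
Q_{r}(h)=r^{-n}\int_{N\cap B_{r}}h^{2},\qquad \dd(N,\tilde N)=\sup_{f}\Big|\int_{N}f-\int_{\tilde N}f\Big|,
\]
where $f$ ranges over the $1$-Lipschitz functions vanishing outside $B_{4}$. The constant $c$ depends only on $k$, $\cone$ and the exponent $\mu$ introduced below.

\section{Preliminary estimates}

We use the following standard facts, for which see [S1, \S\S17, 19, 24, 34].
\begin{itemize}
\item Special Lagrangian cycles with locally bounded mass subconverge, as currents and as measures, to a special Lagrangian cycle. The supports converge locally in the Hausdorff sense.
\item The ratio $\Theta_{N}(p,r)$ is nondecreasing in $r$. Blow-ups are cones, and so are blow-downs when the ratios are bounded.
\item By Allard's theorem, the convergence is smooth near every smooth point of multiplicity one of the limit.
\end{itemize}

Let $\cP$ be the space of real polynomials on $\C^{n}$ of degree at most two whose quadratic part is a traceless Hermitian form. These are the moment maps of $SU(n)\ltimes\C^{n}$, and it is well known that they are harmonic on special Lagrangians [J2].

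\begin{lemma}\label{Lpoly}
Let $N$ be a special Lagrangian cycle in $B_{r}$ and let $h,\tilde h\in\cP$.

\emph{(a)} The function $h$ is harmonic on $N$, and for $s<r$
\[
\sup_{N\cap B_{s}}h^{2}\leq c\,(r-s)^{-n}\int_{N\cap B_{r}}h^{2}.
\]

\emph{(b)} If $h$ and $\tilde h$ vanish on $N$, then $J\nabla h$ is tangent to $N$ almost everywhere, and the Poisson bracket $J\nabla h\cdot\nabla\tilde h$ vanishes on $N$.

\emph{(c)} If $N$ is entire and $y_{1},\dots,y_{k}$ vanish on $N$, then $N=\R^{k}\times N'$ for an entire special Lagrangian cycle $N'$ in $\C^{m}$.
\end{lemma}

\begin{proof}
The Hessian of $h$ commutes with $J$ and is traceless, so its trace on every Lagrangian plane is zero. Since $N$ is stationary, $h$ is weakly harmonic and $h^{2}$ is weakly subharmonic. The mean value inequality [S1, \S17] gives (a).

In (b), $\nabla h$ and $\nabla\tilde h$ are normal to $N$, and $J$ exchanges normal and tangent vectors.

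In (c), each $\partial_{x_{j}}$ is tangent to $N$ by (b). As $\partial N=0$, the homotopy formula shows that $N$ is invariant under the translations of $S$. It is supported in $S\times\C^{m}$, so it is a product.
\end{proof}

Next we describe harmonic functions on $\cyl$. The link of $\cyl$ is the spherical join of $S^{k-1}$ and $\Sigma$, and its Friedrichs Laplacian has discrete spectrum. Write the eigenvalues, with multiplicity, as $\gamma_{a}(\gamma_{a}+n-2)$ with $\gamma_{a}\geq0$. Let $\varphi_{a}$ be corresponding orthonormal eigenfunctions. We call the $\gamma_{a}$ the \emph{degrees} of $\cyl$.

By separation of variables, a weakly harmonic $h\in W^{1,2}_{loc}(\cyl\cap B_{R})$ has an expansion $\sum h_{a}|X|^{\gamma_{a}}\varphi_{a}$. Hence, on $\cyl$,
\begin{equation}\label{Eexp}
Q_{r}(h)=\sum_{a}w_{a}r^{2\gamma_{a}},\qquad w_{a}=\frac{h_{a}^{2}}{n+2\gamma_{a}},\qquad 0<r\leq R.
\end{equation}
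This applies to every locally bounded $h$ that is harmonic on $\cyl\setminus S$. Indeed, $S$ has codimension $m\geq3$ in $\cyl$, so it is removable by the usual cutoff in Caccioppoli's inequality. Let $D(\mu)$ be the number of indices $a$ with $\gamma_{a}<\mu$.

\begin{lemma}\label{Lcyl}
\emph{(a)} Assume \eqref{Espec}. The affine functions vanishing on $\cyl$ are the combinations of $y_{1},\dots,y_{k}$, and $D(\mu)=1+k+2m$ for $\mu$ slightly larger than $1$.

\emph{(b)} The Harvey--Lawson cone in $\C^{m}$ satisfies \eqref{Espec} for every $m\geq3$. For $\cyl=\HL$, that is, for $m=3$ and $k=0$, we have $D(\mu)=13$ for $\mu$ slightly larger than $2$.
\end{lemma}

\begin{proof}
(a) If a nonzero linear function vanished on $\cone$, then $\cone$ would be invariant along a line by Lemma \ref{Lpoly}. It would then be smooth at the origin, hence a plane, and a plane violates \eqref{Espec}. This proves the first claim. It also shows that the $2m$ eigenfunctions in \eqref{Espec} are the linear functions.

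Let $h=|X|^{\gamma_{a}}\varphi_{a}$ with $\gamma_{a}\leq1$. The difference quotients of $h$ in $x_{j}$ are weakly harmonic and bounded in $L^{2}_{loc}$, hence bounded in $W^{1,2}_{loc}$. Thus $\partial_{x_{j}}h\in W^{1,2}_{loc}$ is weakly harmonic and homogeneous of degree $\gamma_{a}-1\leq0$. By \eqref{Eexp} and connectedness it is constant. Therefore $h$ is a linear function of $x$ plus a homogeneous harmonic function on $\cone$ of degree at most one. The latter is affine by \eqref{Espec}.

(b) The link is the flat torus $\{|z_{1}|=\cdots=|z_{m}|=m^{-1/2},\ \sum\arg z_{j}=\text{const}\}$. Its eigenfunctions are the characters $e^{i\nu\cdot\arg z}$ with $\nu\in\mathbb{Z}^{m}/\mathbb{Z}(1,\dots,1)$, and the eigenvalues are
\[
m|\nu|^{2}-\Big(\sum\nu_{j}\Big)^{2}=\sum_{j<l}(\nu_{j}-\nu_{l})^{2}.
\]
For $\nu\neq0$ this is at least $m-1$, with equality only for $\nu=\pm e_{j}$. For $m=3$ the first eigenvalues are $0,2,6$, with multiplicities $1,6,6$. They correspond to the degrees $0,1,2$.
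\end{proof}

Part (a) of the next lemma is a three-circle property of the type introduced in [S2].

\begin{lemma}\label{Lthree}
Suppose $\mu>0$ is not a degree of $\cyl$. There is $\delta_{0}>0$ such that the following hold for every special Lagrangian cycle $N$ in $B_{4}$ with $\dd(N,\cyl)\leq\delta_{0}$.

\emph{(a)} If $h\in\cP$ and $Q_{1}(h)\geq4^{\mu}Q_{1/2}(h)$, then $Q_{2}(h)\geq4^{\mu}Q_{1}(h)$.

\emph{(b)} A subspace of $\cP$ on which $Q_{1}-4^{\mu}Q_{1/2}$ is negative definite has dimension at most $D(\mu)$.
\end{lemma}

\begin{proof}
Suppose $\dd(N_{i},\cyl)\to0$ and $h_{i}\in\cP$ has $Q_{R}(h_{i})$ bounded on $N_{i}$, where $R\leq2$. By Lemma \ref{Lpoly}(a), the $h_{i}$ are uniformly bounded on $N_{i}\cap B_{r}$ for each $r<R$. Away from $S$ the $N_{i}$ converge smoothly, so a subsequence of $h_{i}$ converges to a locally bounded harmonic function $h$ on $(\cyl\setminus S)\cap B_{R}$. A thin neighborhood of $S$ carries little mass. Hence
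\[
Q_{r}(h_{i})\to Q_{r}(h)\ \text{ for } r<R,\qquad Q_{R}(h)\leq\liminf Q_{R}(h_{i}).
\]

If (a) fails along such a sequence, we normalize $Q_{1}(h_{i})=1$. The limit satisfies $Q_{1}(h)=1$, $Q_{1/2}(h)\leq4^{-\mu}$ and $Q_{2}(h)\leq4^{\mu}$. By \eqref{Eexp},
\[
\sum w_{a}=1,\qquad\sum w_{a}\left(4^{\mu-\gamma_{a}}+4^{\gamma_{a}-\mu}\right)\leq2.
\]
This is impossible because no $\gamma_{a}$ equals $\mu$.

If (b) fails, we take $D(\mu)+1$ functions in the subspace that are orthonormal for $Q_{1}$, and pass to the limit in $B_{1}$. Some combination $h$ of the limits, with a unit vector of coefficients, has $w_{a}=0$ whenever $\gamma_{a}<\mu$. It satisfies $Q_{1}(h)\leq1$ and $Q_{1/2}(h)\geq4^{-\mu}$. In particular $h\neq0$, and then \eqref{Eexp} gives $Q_{1/2}(h)<4^{-\mu}Q_{1}(h)$, a contradiction.
\end{proof}

\begin{proposition}\label{Pcount}
Let $\mu$ and $\delta_{0}$ be as in Lemma \ref{Lthree}, and let $V$ be a subspace of $\cP$. Suppose that for each $r\in[\rho,t]$ the cycle $N/r$ is within $\dd$-distance $\delta_{0}$ of some rotation of $\cyl$. Then there is a subspace $W\subset V$ of codimension at most $D(\mu)$ such that
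\begin{equation}\label{Edecay}
\sup_{N\cap B_{r}}|h|\leq c\left(\frac{r}{t}\right)^{\mu}\sup_{N\cap B_{t}}|h|\qquad\text{for } h\in W,\ \ \rho\leq r\leq t.
\end{equation}
If the hypothesis holds for all $r\geq\rho$ and the members of $V$ have degree less than $\mu$, then every $h\in W$ vanishes on $N$.
\end{proposition}

\begin{proof}
The space $\cP$ is invariant under rotations and dilations. By Lemma \ref{Lthree}(b), the form $Q_{\rho}-4^{\mu}Q_{\rho/2}$ is nonnegative on a subspace $W\subset V$ of codimension at most $D(\mu)$. This subspace does not depend on $t$.

For $h\in W$, Lemma \ref{Lthree}(a) and induction give $Q_{2r}(h)\geq4^{\mu}Q_{r}(h)$ for all $r=2^{j}\rho\leq t$, $j\geq0$. Hence $Q_{r}(h)\leq c(r/t)^{2\mu}Q_{t}(h)$ for $\rho\leq r\leq t$, and \eqref{Edecay} follows from Lemma \ref{Lpoly}(a). For the last claim, let $t\to\infty$.
\end{proof}

From now on we assume \eqref{Espec}. We fix $\mu=1+\alpha\in(1,2)$, not a degree, with $D(\mu)=1+k+2m$. We also decrease $\delta_{0}$ so that $\dd(N,\cyl)\leq\delta_{0}$ forces $N$ to meet $B_{1}$.

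\begin{proposition}\label{Paff}
Under the hypothesis of Proposition \ref{Pcount}, and with $t/\rho$ sufficiently large, there is a $k$-dimensional space $W$ of affine functions such that, for $\ell\in W$ and $\rho\leq r\leq t$,
\begin{equation}\label{Eaff}
|\ell(0)|\leq c\rho|\nabla\ell|,\qquad\sup_{N\cap B_{r}}|\ell|\leq c\,r\left(\frac{r}{t}\right)^{\alpha}|\nabla\ell|.
\end{equation}
If the hypothesis holds for all $r\geq\rho$, we may take $W$ to vanish on $N$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{Pcount} to the affine functions, which form a space of dimension $D(\mu)+k$. Since $N$ meets $B_{\rho}$,
\[
|\ell(0)|\leq\rho|\nabla\ell|+c(\rho/t)^{\mu}\left(|\ell(0)|+t|\nabla\ell|\right).
\]
This gives the first inequality. The second then follows from \eqref{Edecay}.
\end{proof}

Finally, we recall the \L ojasiewicz--Simon inequality [S2, Theorem 3] for the closed minimal submanifold $\Sigma$ of the sphere $S^{2n-1}$. There is $\theta\in(0,1/2]$ such that every normal graph $\Sigma'$ over $\Sigma$ with sufficiently small $C^{3}$ norm satisfies
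\begin{equation}\label{ELS}
\big||\Sigma'|-|\Sigma|\big|^{1-\theta}\leq c\,\|H_{\Sigma'}\|_{L^{2}}.
\end{equation}
Here $|\cdot|$ denotes volume and $H_{\Sigma'}$ is the mean curvature in the sphere.

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{Tsplit}]
Let $N/\rho_{i}\to\cyl$. By monotonicity the density ratios of $N$ are bounded. In Steps A--C we show that $N/r\to\cyl$ as $r\to\infty$.

Suppose not, and fix a small $\delta\in(0,\delta_{0}/2)$. There are $s_{i}>\rho_{i}$ with
\[
\dd(N/r,\cyl)\leq\delta\ \text{ for }\rho_{i}\leq r\leq s_{i},\qquad\dd(N/s_{i},\cyl)=\delta.
\]
Along a subsequence, $N/s_{i}$ converges to a cone $\cyl'$ with $\dd(\cyl',\cyl)=\delta$. Both $\cyl$ and $\cyl'$ are invariant under dilations. So we can choose $t_{i}$ with $t_{i}/s_{i}\to\infty$ and $\dd(N/r,\cyl)\leq2\delta$ for $\rho_{i}/8\leq r\leq t_{i}$.

Step A. We first find approximate translation symmetries. Let $W_{i}$ be given by Proposition \ref{Paff} on the interval $[\rho_{i}/8,t_{i}]$, and put
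\[
S_{i}=\{J\nabla\ell:\ell\in W_{i}\},\qquad\varepsilon(r)=(r/t_{i})^{\alpha}.
\]
The space $S_{i}$ has dimension $k$. Take $\ell_{i}\in W_{i}$ with $|\nabla\ell_{i}|=1$. By \eqref{Eaff}, the functions $\ell_{i}(\rho_{i}X)/\rho_{i}$ subconverge to an affine function vanishing on $\cyl$. Lemma \ref{Lcyl} then shows that $S_{i}\to S$.

Applying \eqref{Eaff} at the scale $s_{i}$, we find that $y_{1},\dots,y_{k}$ vanish on $\cyl'$. Thus $\cyl'=\R^{k}\times\cone'$ by Lemma \ref{Lpoly}(c). We will reach a contradiction by proving that $\cone'=\cone$.

Step B. We slice $N$. By Allard's theorem, in the region
\[
\rho_{i}/8\leq|X|\leq8s_{i},\qquad\operatorname{dist}(X,S)\geq|X|/2,
\]
the cycle $N$ is a smooth graph over $\cyl$ of multiplicity one. Its scale-invariant $C^{5}$ norm is as small as we please if $\delta$ is small. For large $i$,
\[
\Gamma=N\cap S_{i}^{\perp}\cap\{\rho_{i}/4\leq|X|\leq4s_{i}\}
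\]
is therefore a smooth $m$-dimensional graph over $\cone$, with small scale-invariant $C^{4}$ norm. We claim that its mean curvature $H$ in $\C^{n}$ satisfies
\begin{equation}\label{EH}
|X||H|+|X|^{2}|\nabla H|\leq c\,\varepsilon(|X|).
\end{equation}

Let $e=J\nabla\ell\in S_{i}$ be a unit vector, and let $e^{\top},e^{\perp}$ be its components tangent and normal to $N$. Then $e^{\perp}=J\nabla^{N}\ell$. Since $\ell$ is harmonic on $N$, \eqref{Eaff} and interior estimates give, along $\Gamma$,
\[
|X|^{l}|\nabla^{l}e^{\perp}|\leq c\,\varepsilon(|X|),\qquad l=0,1,2.
\]
The second fundamental form $A$ of $N$ satisfies $A(e^{\top},\cdot)=-\nabla^{\perp}e^{\perp}$. The orthogonal complement of $T\Gamma$ in $TN$ is $E=\{e^{\top}:e\in S_{i}\}$.

The component of $H$ normal to $N$ is $\operatorname{tr}_{T\Gamma}A$, and this equals $-\operatorname{tr}_{E}A$ because $N$ is minimal. The other component of $H$ lies in $E$. It is determined by the relations
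\[
H\cdot e^{\top}=-(\operatorname{tr}_{T\Gamma}A)\cdot e^{\perp},
\]
which hold because $\Gamma\subset S_{i}^{\perp}$. These formulas and their first derivatives give \eqref{EH}.

Step C. We apply \eqref{ELS} to $\Gamma$. In this step $\top$, $\perp$ and $A$ refer to $\Gamma$. Put $\psi=X^{\perp}/|X|$ and $r_{j}=2^{j}\rho_{i}$, and define $I$ by $r_{I}\leq s_{i}<r_{I+1}$. The set $\Sigma_{r}=(\Gamma\cap\partial B_{r})/r$ is the graph of a small normal section $v_{r}$ over $\Sigma$. Set
\begin{gather*}
a_{j}^{2}=\int_{\Gamma\cap(B_{r_{j+1}}\setminus B_{r_{j}})}\frac{|\psi|^{2}}{|X|^{m}},\qquad
F_{j}=\int_{\Sigma_{r_{j}}}\sqrt{1-|\psi|^{2}}\ -|\Sigma|,\\
\varepsilon_{j}=\varepsilon(r_{j}),\qquad b_{j}=a_{j-1}+a_{j}+\varepsilon_{j}.
\end{gather*}
Every blow-down of $N$ is a cone, and $s_{i}/t_{i}\to0$. Hence $\max_{0\leq j\leq I}b_{j}\to0$ as $i\to\infty$.

We have $\operatorname{div}_{\Gamma}(X/|X|^{m})=m|\psi|^{2}/|X|^{m}$ and $H\cdot X=H\cdot X^{\perp}$. The divergence theorem and \eqref{EH} yield
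\begin{equation}\label{Emon}
\left|F_{j+1}-F_{j}-m\,a_{j}^{2}\right|\leq c\,\varepsilon_{j}a_{j},\qquad-1\leq j\leq I.
\end{equation}

Next, $\nabla^{\perp}X^{\perp}=-A(X^{\top},\cdot)$. By the Codazzi equation,
\[
\triangle^{\perp}X^{\perp}+\sum_{p,q}(A_{pq}\cdot X^{\perp})A_{pq}=-\nabla^{\perp}_{X^{\top}}H-H.
\]
Interior estimates and \eqref{EH} give $|\psi|+|\nabla^{\perp}X^{\perp}|\leq c\,b_{j}$ on $\Gamma\cap\partial B_{r_{j}}$ for $0\leq j\leq I$.

Let $\nu=X^{\top}/|X^{\top}|$. The mean curvature of $\Gamma\cap\partial B_{r}$ in $\C^{n}$ is $H-A(\nu,\nu)+\kappa\nu$ with $|\kappa|\leq c/r$. Its mean curvature in $\partial B_{r}$ is the part of this vector orthogonal to $X$. The part of $\nu$ orthogonal to $X$ has length $|\psi|$, and $|A(\nu,\nu)|\leq c|\nabla^{\perp}X^{\perp}|/r$. Consequently $|H_{\Sigma_{r_{j}}}|\leq c\,b_{j}$. Since $F_{j}$ differs from $|\Sigma_{r_{j}}|-|\Sigma|$ by $O(b_{j}^{2})$, \eqref{ELS} gives
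\begin{equation}\label{EF}
|F_{j}|^{1-\theta}\leq c\,b_{j},\qquad0\leq j\leq I.
\end{equation}

The numbers $\varepsilon_{j}$ grow geometrically. By \eqref{Emon} we can fix a constant $K$ such that $g_{j}=F_{j}+K\varepsilon_{j}^{2}$ satisfies $g_{j+1}-g_{j}\geq a_{j}^{2}+\varepsilon_{j}^{2}$. Put $d_{j}=g_{j+1}-g_{j-1}$. Using \eqref{EF} and $\theta\leq1/2$, we get
\[
b_{j}^{2}\leq3d_{j},\qquad|g_{j}|^{1-\theta}\leq c\,d_{j}^{1/2},\qquad0\leq j\leq I.
\]
Moreover, \eqref{Emon} and \eqref{EF} show that $\max_{-1\leq j\leq I+1}|g_{j}|\to0$ as $i\to\infty$.

Let $\Phi(g)=|g|^{\theta}\operatorname{sign}g$. On the interval $[g_{j-1},g_{j+1}]$ we have $|g|\leq|g_{j}|+d_{j}$, so
\[
\Phi(g_{j+1})-\Phi(g_{j-1})\geq\frac{\theta\,d_{j}}{(|g_{j}|+d_{j})^{1-\theta}}\geq c^{-1}d_{j}^{1/2}\geq c^{-1}a_{j}.
\]
The left side telescopes, and therefore $\sum_{j=0}^{I}a_{j}\to0$ as $i\to\infty$.

As $r$ varies, $\Sigma_{r}$ moves in the sphere with normal speed at most $c|\psi|/r$. Thus
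\[
\|v_{s_{i}}-v_{\rho_{i}}\|_{L^{2}(\Sigma)}\leq c\sum_{j=0}^{I}a_{j}\to0.
\]
Since $v_{\rho_{i}}\to0$, also $v_{s_{i}}\to0$. But $\Sigma_{s_{i}}$ converges to the link of $\cone'$, which has multiplicity one. Hence $\cone'=\cone$, contradicting $\dd(\cyl',\cyl)=\delta$.

Step D. We now know that $N/r\to\cyl$. By Proposition \ref{Paff}, a $k$-dimensional space of affine functions vanishes on $N$. Their linear parts vanish on $\cyl$, so by Lemma \ref{Lcyl} the linear parts span the same space as $y_{1},\dots,y_{k}$. Thus $y$ is constant on $N$. After a translation, Lemma \ref{Lpoly}(c) gives $N=\R^{k}\times N'$, and $N'/r\to\cone$.
\end{proof}

For the rest of the paper, $\cone=\HL$.

\begin{proof}[Proof of Theorem \ref{THL}]
By Theorem \ref{Tsplit} and Lemma \ref{Lcyl}(b), we may assume that $k=0$ and $N/r\to\cone$. By Allard's theorem, outside a large ball $N$ is a connected smooth submanifold of multiplicity one.

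Step A. We show that $N$ has a torus of symmetries. In $\C^{3}$ the space $\cP$ has dimension $1+6+8=15$. Apply Proposition \ref{Pcount} with an exponent slightly larger than $2$, for which $D=13$. It gives a two-dimensional subspace of $\cP$ vanishing on $N$.

If $h\in\cP$ vanishes on $N$, its homogeneous part of highest degree vanishes on $\cone$. Hence no nonzero affine function vanishes on $N$. A Hermitian form vanishing on $\cone$ is diagonal, because the functions $z_{j}\bar z_{l}$, $j\neq l$, restrict to distinct nontrivial characters of $\Sigma$. So our subspace has a basis
\[
h_{j}=|z_{j}|^{2}-|z_{3}|^{2}+\ell_{j},\qquad j=1,2,
\]
with $\ell_{j}$ affine. The corresponding Hamiltonian vector fields are
\[
\tfrac12J\nabla h_{j}=i(D_{j}z+\beta_{j}),\qquad D_{1}=\operatorname{diag}(1,0,-1),\quad D_{2}=\operatorname{diag}(0,1,-1),
\]
with $\beta_{j}\in\C^{3}$.

The Poisson bracket of $h_{1}$ and $h_{2}$ is affine, and it vanishes on $N$ by Lemma \ref{Lpoly}(b). So it is zero, which implies $D_{1}\beta_{2}=D_{2}\beta_{1}$. In components this reads $\beta_{21}=\beta_{12}=0$ and $\beta_{13}=\beta_{23}$. Therefore $\beta_{j}=D_{j}p$ for $p=(\beta_{11},\beta_{22},-\beta_{13})$.

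After a translation we may thus assume $\beta_{1}=\beta_{2}=0$. Then there are constants $a_{j}\geq0$ with $\min a_{j}=0$ such that
\begin{equation}\label{Emom}
|z_{1}|^{2}-a_{1}=|z_{2}|^{2}-a_{2}=|z_{3}|^{2}-a_{3}\quad\text{on }N,
\end{equation}
and the fields $X_{j}=iD_{j}z$ are tangent to $N$.

Step B. We find one more conserved quantity. The form $\Omega=dz_{1}\wedge dz_{2}\wedge dz_{3}$ satisfies
\[
\Omega(X_{1},X_{2},\cdot)=-d(z_{1}z_{2}z_{3}),
\]
and $\operatorname{Im}\Omega$ vanishes on $N$. So $f=\operatorname{Im}(z_{1}z_{2}z_{3})$ has zero tangential gradient almost everywhere on $N$. It equals a constant $b$ on the end of $N$. The vector field $(f-b)^{2}X$ then has compact support on $N$, and its tangential divergence is $3(f-b)^{2}$. Since $N$ is stationary, $f=b$ on all of $N$.

Step C. Let $Y$ be the subset of $\C^{3}$ defined by \eqref{Emom} and $f=b$, so that $N\subset Y$. Put $s=\operatorname{Re}(z_{1}z_{2}z_{3})$. For each value of $s$, the equation $\prod(\tau+a_{j})=s^{2}+b^{2}$ has exactly one root $\tau\geq0$. So each level set of $s$ in $Y$ is a single orbit of the diagonal torus of $SU(3)$. The set $Y$ is a smooth $3$-manifold wherever at most one $z_{j}$ vanishes. As $s\to\pm\infty$, it is asymptotic to $\pm\cone$.

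Unless $b=0$ and at least two of the $a_{j}$ vanish, $Y$ is smooth and connected. In that case the constancy theorem [S1, \S26] forces $N$ to contain both ends of $Y$, which is impossible.

In the remaining case, $Y\cap\{s=0\}$ is a circle or a point, and each of $Y\cap\{\pm s>0\}$ is smooth and connected. The constancy theorem shows that $N$ is $Y\cap\{s\geq0\}$ with multiplicity one. This set is one of the $L_{j,a}$.
\end{proof}

Let $\cM$ consist of the zero cycle, the special Lagrangian planes of multiplicity one, and all rotated and translated copies of the cycles $\R^{k}\times L_{j,a}$, $a\geq0$. This family is invariant under dilations. It is also compact, because $L_{j,1}$ is smooth, embedded and asymptotically conical.

\begin{proposition}\label{Pgap}
There is $\delta_{1}>0$ such that every entire special Lagrangian cycle $N$ with $\dd(N/R,\cM)\leq\delta_{1}$ for all large $R$ belongs to $\cM$.
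\end{proposition}

\begin{proof}
It suffices to prove this for cones. Indeed, a tangent cone at infinity of $N$ is then zero, a plane or a rotation of $\cyl$. In the first two cases $N$ is zero or a plane by monotonicity. In the third case Theorem \ref{THL} applies.

So let $K_{l}$ be cones with $\dd(K_{l},\cM)\to0$. We must show that $K_{l}\in\cM$ for large $l$. A subsequence converges to a cone that agrees in $B_{4}$ with a member of $\cM$. This limit is zero, a plane or a rotation of $\cyl$. In the first two cases $K_{l}$ is zero or a plane, by the lower bound on density and Allard's theorem. We may therefore assume $K_{l}\to\cyl$.

By Proposition \ref{Paff}, a $k$-dimensional space of linear functions vanishes on $K_{l}$. These spaces converge to the span of the $y_{j}$, and their gradients span isotropic subspaces by Lemma \ref{Lpoly}(b). After rotations tending to the identity, we get $K_{l}=\R^{k}\times\cone_{l}$ with $\cone_{l}\to\cone$. The link of $\cone_{l}$ is smooth and connected, with multiplicity one.

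By Proposition \ref{Pcount} in $\C^{3}$, a two-dimensional subspace of $\cP$ vanishes on $\cone_{l}$, and so does each homogeneous part of its members. For large $l$ no nonzero affine function vanishes on $\cone_{l}$. Hence the traceless Hermitian forms vanishing on $\cone_{l}$ make up a space of dimension at least two. The dimension is exactly two for large $l$, because it is two for $\cone$.

By Lemma \ref{Lpoly}(b), this space is a Lie subalgebra of $\mathfrak{su}(3)$. Being two-dimensional, it is abelian, so after a rotation it consists of the diagonal forms. As in Step B above, $\operatorname{Im}(z_{1}z_{2}z_{3})$ is then constant on $\cone_{l}$, hence zero. Thus $\cone_{l}=\cone$ or $\cone_{l}=-\cone$. The latter is the image of $\cone$ under the rotation $z\mapsto(z_{2},z_{1},-z_{3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tloc}]
Let $\dd(N_{i},\cyl)\to0$. It is enough to verify the conclusions for large $i$. Write $N_{p,r}=(N_{i}-p)/r$, where always $p\in B_{2}$ and $0<r\leq1/4$. Let $\Theta>1$ be the density of $\cyl$ along $S$.

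Step A. We claim that
\begin{equation}\label{Eall}
\sup_{p,r}\dd(N_{p,r},\cM)\to0\qquad\text{as }i\to\infty.
\end{equation}
Otherwise there are $\delta\in(0,\delta_{1})$, points $p_{i}$ and largest radii $r_{i}$ with $\dd(N_{p_{i},r_{i}},\cM)\geq\delta$. Since $N_{i}\to\cyl$, we have $r_{i}\to0$. By monotonicity, $N_{p_{i},r_{i}}$ subconverges to an entire cycle $M$. It satisfies $\dd(M,\cM)\geq\delta$, while $\dd(M/R,\cM)\leq\delta$ for all $R>1$. This contradicts Proposition \ref{Pgap}.

By \eqref{Eall} and Proposition \ref{Pgap}, every limit of $N_{p_{i},r_{i}}$ with $r_{i}\to0$ lies in $\cM$. For large $i$, so does every tangent cone of $N_{i}$ in $B_{2}$. In particular, at a singular point the density is $\Theta$ and each tangent cone is a rotation of $\cyl$.

Call the pair $(p,r)$ \emph{$\delta$-good} if $\dd(N_{p,r},U\cyl)<\delta$ for some rotation $U$. A member of $\cM$ with density ratio $\Theta$ in $B_{1}$ is conical outside $B_{1}$, by monotonicity. Since it is invariant along a line, it is a rotation of $\cyl$. So \eqref{Eall} and compactness give, for each $\delta>0$, a number $\sigma\in(0,\Theta-1)$ such that for large $i$
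\begin{equation}\label{Egood}
\Theta_{N_{i}}(p,r)\geq\Theta-\sigma\quad\Longrightarrow\quad(p,r')\text{ is }\delta\text{-good for all }r'\in[r,1/4].
\end{equation}

Step B. We control the axes. Let $\tau>0$. We claim that, for $\delta$ small and $i$ large, the following holds: if the conclusion of \eqref{Egood} is true and $\dd(N_{p,r},U\cyl)<\delta$, then $US$ is within angle $\tau$ of $S$.

Fix a small $r_{0}$. For $r\geq r_{0}$ the claim follows from $N_{i}\to\cyl$. For $r<r_{0}$, apply Proposition \ref{Paff} to $N_{i}-p$ on $[r,1/4]$. Use \eqref{Eaff} at the two scales $r$ and $r_{0}$. At each of them, $J\nabla W$ is within angle $c\,r_{0}^{\alpha}+o(1)$ of the axis of the approximating cylinder, where $o(1)\to0$ as $\delta\to0$. So the two axes are close to each other, and the claim follows.

Now let $p,p'\in B_{2}$ be singular points of $N_{i}$ with $r=|p'-p|\leq1/4$. Then \eqref{Egood} applies to $(p,r)$. By Allard's theorem, $(p'-p)/r$ is close to the axis of the approximating cylinder, and therefore close to $S$. When $|p'-p|>1/4$ the same conclusion holds, because the singular sets converge into $S$. Thus, for large $i$, the singular set in $Z$ is contained in a graph over $S$ with Lipschitz constant at most $\eta$.

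Step C. We follow the periods through the scales. The shortest closed geodesics of the flat torus $\Sigma$ are the circles
\begin{equation}\label{Ecirc}
\phi\mapsto(e^{i\phi}z_{1},e^{-i\phi}z_{2},z_{3}),\qquad0\leq\phi\leq2\pi,
\end{equation}
and those obtained by permuting the coordinates. They generate $H_{1}(\Sigma)$.

Let $(p,r)$ be $\delta$-good, with $\delta$ small. Then $N_{p,r}$ is a smooth graph over $U\cyl$ near $U\Sigma$. Lift the shortest closed geodesics of $U\Sigma$ to $N_{i}$, and let $P(p,r)$ be the largest value of $|\int\lambda|$ on these lifts.

The form $\lambda$ is closed on the regular part of $N_{i}$. The family of geodesics depends only on the cone $U\cyl$, and it depends on it continuously. Hence $P$ is well defined and locally constant on the set of $\delta$-good pairs. Clearly $P(p,r)\leq c\,r^{2}$.

At $r=1/4$, the lifts are homotopic in the graphical part of $N_{i}$ to the corresponding circles on $T$. Consequently, for all pairs as in \eqref{Egood}, $P(p,r)$ equals one number $P_{i}$. This number vanishes exactly when $\lambda|_{T}$ is exact.

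If $N_{i}$ has a singular point $p\in Z$, then $P_{i}=P(p,r)\leq c\,r^{2}$ for all small $r$. So $P_{i}=0$, which proves (a).

Step D. Suppose that, along a subsequence, a slice $Z_{i}=Z\cap\{x=x_{i}\}$ with $|x_{i}|\leq1$ contains no singular point of $N_{i}$. We show that $P_{i}\neq0$ for large $i$.

Among the pairs $(q,r)$ with $q\in Z_{i}$ and $\Theta_{N_{i}}(q,r)\geq\Theta-\sigma$, choose $(q_{i},r_{i})$ with the smallest radius. The minimum is attained and positive, since otherwise $Z_{i}$ would contain a point of density at least $\Theta-\sigma>1$. From $N_{i}\to\cyl$ we get $r_{i}\to0$ and $\operatorname{dist}(q_{i},S)\to0$.

A subsequence of $N_{q_{i},r_{i}}$ converges to some $M\in\cM$ with $\Theta_{M}(0,1)>1$. Thus $M$ is a translate of some $U(\R^{k}\times L_{j,a})$. Step B, applied at the scale $Rr_{i}$ for a large $R$, shows that $US$ is close to $S$.

If $a=0$, the axis of $M$ meets $S^{\perp}$ at a point $q$. Then $q_{i}+r_{i}q\in Z_{i}$ and
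\[
\Theta_{N_{i}}(q_{i}+r_{i}q,\,r_{i}/2)\to\Theta,
\]
contrary to the choice of $r_{i}$. Hence $a>0$.

The integral of $\lambda$ over the circle \eqref{Ecirc} is $\pm\pi(|z_{1}|^{2}-|z_{2}|^{2})$. So on $L_{j,a}$ the largest period among the three families of circles is $\pi a$. For large $R$ we obtain
\[
r_{i}^{-2}P_{i}=r_{i}^{-2}P(q_{i},Rr_{i})\to\pi a>0.
\]

Therefore, when $\lambda|_{T}$ is exact, every slice contains a singular point. By Step B, the singular set in $Z$ is then a Lipschitz graph over all of $\{|x|\leq1\}$.

Finally, let $p$ be a singular point and $U\cyl$ a tangent cone at $p$. Apply Step B to the rescalings of $N_{i}$ at $p$ that converge to $U\cyl$. It shows that the chords joining singular points near $p$ make an arbitrarily small angle with $US$. So the graph is strictly differentiable at each of its points, hence of class $C^{1}$. This proves (b).
\end{proof}

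\end{document}
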